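\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ah}{\mathfrak{a}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Dom}{Dom}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}

\title{Universality for interacting fermions in one dimension and Haldane's relation for convex repulsive potentials}
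\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of one-dimensional fermions with a convex, singular, repulsive pair potential, such as $g|x|^{-\gamma}$ with $\gamma>2$. For every coupling and every density, we prove that the density fluctuations are those of a Luttinger liquid. Linear statistics at macroscopic and mesoscopic scales, as well as counting statistics, obey the central limit theorems of the circular $\beta$-ensemble. The value of $\beta$ is given by Haldane's relation in terms of the compressibility, which we show to be finite and continuous. In a convex trap, the local statistics depend on the external potential only through the local density, and the macroscopic fluctuations form an inhomogeneous Gaussian field. The proofs use neither integrability nor a small parameter.
\end{abstract}

\tableofcontents

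\section{Introduction}

Consider $N$ spinless fermions on a circle of length $L=N\ell$, which repel each other through a potential $w:(0,\infty)\to(0,\infty)$. List their positions in increasing order and extend them by $x_{j+N}=x_j+L$. The Hamiltonian is
\[
H_{N,\ell}=-\frac12\sum_{j=1}^N\partial_{x_j}^2+\sum_{j=1}^N\sum_{m\ge1}w(x_{j+m}-x_j),
\]
with periodic boundary conditions for odd $N$ and antiperiodic ones for even $N$. An antisymmetric wave function is determined by its values on ordered configurations, and it vanishes when two particles meet. Hence the ground state $\Psi$ is unique, rotation invariant, and positive on ordered configurations. Let $E_N(\ell)$ be its energy. Sampling the positions from $\Psi^2$ gives a stationary point process $\X_{N,\ell}=\sum_{j\in\Z}\delta_{x_j}$ on $\R$, with intensity $1/\ell$.

For $w=0$ this process is determinantal. Deleporte and Lambert \cite{DL1,DL2} used that structure to prove universality and central limit theorems (CLTs) for free fermions. On the basis of the solvable case $w(r)\propto r^{-2}$, they suggested that $\beta$-ensembles belong to the universality class of certain interacting Fermi gases \cite[Section 1.2.1]{DL1}. The quantitative form of this expectation is Haldane's Luttinger liquid conjecture \cite{Hal}. It predicts that the long-wavelength density fluctuations are Gaussian, that a single sound mode carries them, and that the equation of state determines their variance. We prove these three statements for an open-ended class of potentials, at any strength of the interaction.

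\subsection{Main results}

\subsubsection{Setting and assumptions}
The following hypothesis is in force throughout.
\begin{enumerate}
\item[(W)] $w\in C^\infty((0,\infty))$, $w(r)\to0$ as $r\to\infty$, and $r^2w(r)\to\infty$ as $r\to0$. There are $\gamma'\ge\gamma>1$ and $C>0$ such that
\[
C^{-1}(1+r)^{-\gamma'-2}\le w''(r)\le C\big(r^{-\gamma'-2}+r^{-\gamma-2}\big),\qquad r>0.
\]
\end{enumerate}
It covers $w(r)=gr^{-\gamma}$ for all $g>0$ and $\gamma>2$. The cases $\gamma=3$ and $\gamma=6$ are the standard models of dipolar and Rydberg gases \cite{CODC,DPZ}.

\subsubsection{Thermodynamic limit}

\renewcommand\thetheorem{I}
\begin{theorem}\label{thm:thermo}
For every $\ell>0$, the process $\X_{N,\ell}$ converges in distribution as $N\to\infty$ to a stationary point process $\X_{\infty,\ell}$. The limit $\sigma(\ell)=\lim_N E_N(\ell)/N$ exists, $\sigma\in C^2((0,\infty))$, and $\sigma''>0$.
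\end{theorem}

We can therefore define
\begin{equation}\label{eq:beta}
\cc=\sqrt{\sigma''(\ell)},\qquad v_{\rm s}=\ell\cc,\qquad \beta=\frac{2\ell^2}{\pi}\sqrt{\sigma''(\ell)}.
\end{equation}
Here $v_{\rm s}$ is the thermodynamic sound velocity. In terms of the Luttinger parameter $K=2/\beta$, \eqref{eq:beta} is Haldane's relation $Kv_{\rm s}=\pi/\ell$.

\subsubsection{Gaussian fluctuations at macroscopic and mesoscopic scales}
Fix $\ell>0$ and write $\X=\X_{N,\ell}$. We denote by $\hat h_n$ the Fourier coefficients of a $2\pi$-periodic function, and by $\hat h$ the unitary Fourier transform on $\R$.

\renewcommand\thetheorem{II.1}
\begin{theorem}\label{thm:clt}
The following limits hold in distribution and for all moments as $N\to\infty$.
\begin{enumerate}
\item If $h\in C^\infty(\R/2\pi\Z,\R)$, then
\[
\sum_{j=1}^Nh(2\pi x_j/L)-N\hat h_0\ \Rightarrow\ \Nor\Big(0,\frac2\beta\sum_{n\in\Z}|n||\hat h_n|^2\Big).
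\]
\item If $h\in C_c^\infty(\R,\R)$, $\Lambda\to\infty$ and $\Lambda/L\to0$, then
\[
\X\big(h(\cdot/\Lambda)\big)-\frac\Lambda\ell\int h\ \Rightarrow\ \Nor\Big(0,\frac1{\pi\beta}\int_\R|q||\hat h(q)|^2\dd q\Big).
\]
\item If $\Lambda\to\infty$ and $\Lambda\le L/2$, then
\[
\frac{\X([0,\Lambda])-\Lambda/\ell}{\sqrt{\log\Lambda}}\ \Rightarrow\ \Nor\Big(0,\frac2{\pi^2\beta}\Big).
\]
\end{enumerate}
Statements 2 and 3 also hold for $\X_{\infty,\ell}$ as $\Lambda\to\infty$.
\end{theorem}

The next theorem says that one phonon exhausts the dynamic structure factor.

\renewcommand\thetheorem{II.2}
\begin{theorem}\label{thm:phonon}
Fix $n\in\Z\setminus\{0\}$ and let $\rho_n=\sum_{j=1}^Ne^{2\pi inx_j/L}$. As $N\to\infty$, the spectral measure of $L\big(H_{N,\ell}-E_N(\ell)\big)$ in the vector $\rho_n\Psi$ converges weakly to $\frac{2|n|}{\beta}\,\delta_{2\pi|n|v_{\rm s}}$.
\end{theorem}

\subsubsection{Universality in a confining potential}
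Let $V\in C^\infty(\R,\R_+)$ satisfy $c\le V''\le C$ for some $c>0$. Let $x_1<\dots<x_N$ be distributed according to the fermionic ground state on $\R$ of
\begin{equation}\label{eq:trap}
-\frac12\sum_{j=1}^N\partial_{x_j}^2+\sum_{i<j}w(x_j-x_i)+\sum_{j=1}^NV(x_j/N).
\end{equation}
In the variable $x/N$ this is the semiclassical scaling $\hbar=1/N$, with interaction energy of the same order as the kinetic energy. Put $y_j=j/(N+1)$.

\renewcommand\thetheorem{III.1}
\begin{theorem}\label{thm:local}
There is a unique $\xi\in C^1((0,1))\cap L^2$ with $\xi'>0$ such that
\begin{equation}\label{eq:profile}
\sigma'(\xi'(y))=\int_0^yV'(\xi)\quad(0<y<1),\qquad\int_0^1V'(\xi)=0 .
\end{equation}
For each $y\in(0,1)$, $x_{\lceil Ny\rceil}/N\to\xi(y)$ in probability. Moreover, let $\Phi$ be a bounded continuous function of $m$ consecutive gaps, and let $\langle\Phi\rangle_\ell$ be its expectation under the Palm measure of $\X_{\infty,\ell}$. Then
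\[
\frac1N\sum_{j=1}^{N-m}\Big|\E\,\Phi(x_{j+1}-x_j,\dots,x_{j+m}-x_{j+m-1})-\langle\Phi\rangle_{\xi'(y_j)}\Big|\to0 .
\]
\end{theorem}

Let $\A$ be the self-adjoint operator on $L^2(0,1)$ with quadratic form
\begin{equation}\label{eq:A}
\int_0^1\Big(\sigma''(\xi')|u'|^2+V''(\xi)|u|^2\Big)\dd y,
\end{equation}
defined for all $u\in L^2\cap H^1_{\rm loc}$ which make it finite. This is the Hessian at $\xi$ of the local density energy $\int\sigma(\xi')+V(\xi)$.

\renewcommand\thetheorem{III.2}
\begin{theorem}\label{thm:trap}
Let $h\in C^1(\R,\R)$ have a bounded derivative, and let $f=h'\circ\xi$. Then, with convergence of the variance,
\[
\sum_{j=1}^N\big(h(x_j/N)-\E h(x_j/N)\big)\ \Rightarrow\ \Nor\Big(0,\tfrac12\langle f,\A^{-1/2}f\rangle\Big).
\]
\end{theorem}

\subsection{Discussion and related works}

\subsubsection{Free fermions and random matrices}
For $w=\lambda(\lambda-1)r^{-2}$, Sutherland \cite{Sut} found that $\Psi^2$ is the circular $\beta$-ensemble with $\beta=2\lambda$, and that $\sigma(\ell)=\lambda^2\pi^2/6\ell^2$. This agrees with \eqref{eq:beta}. The limits in Theorem~\ref{thm:clt} are those of that ensemble \cite{Joh,Kil,Lam}. The agreement concerns large scales only: the gaps of $\X_{\infty,\ell}$ have all negative moments, so this process is not a Sine$_\beta$ process. Theorem~\ref{thm:trap} is the interacting counterpart of the CLT of \cite{DL2}. It confirms, for our models, the inhomogeneous Gaussian field predicted in \cite{BrD}; see also \cite{SLMS}.

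\subsubsection{Luttinger liquids}
Rigorous results have come from exact solutions \cite{ML,Sut}, and from the renormalisation group at weak coupling \cite{BGPS}. The latter also yields Haldane's relations for weakly interacting spin chains \cite{BM}. For power-law repulsion, the evidence was numerical or heuristic \cite{CODC,DPZ}. To our knowledge, the present results are the first for a non-solvable continuum Fermi gas at arbitrary coupling.

\subsubsection{Gradient fields}
In imaginary time, the ordered particles form a convex gradient field on $\Z\times\R$. For uniformly convex lattice fields, Gaussian limits were derived from the Helffer--Sj\"ostrand representation and homogenisation in \cite{NS,GOS}, and the surface tension was shown to be $C^2$ in \cite{AW}. See \cite{AT} for Hessians unbounded above and \cite{Bou} for the classical Riesz gas. We follow the same philosophy, but our Hessian is long-range, unbounded and degenerate.

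In place of the Helffer--Sj\"ostrand representation, we use a variational formula over processes \emph{adapted} to the noise of the ground state diffusion. It is a second variation of the stochastic control representation \cite{BD}, and it relies on the Euclidean form of Nelson's stochastic Newton equation \cite{Nel}. The coupling in Section~\ref{sec:micro} adapts an idea of Funaki and Spohn \cite{FS}. The truncation in Lemma~\ref{lem:cell} is a device from degenerate homogenisation \cite{NSS}. Gaussianity is obtained by Stein's method, in the spirit of \cite{LLW}.

\subsubsection{Perspectives}
Hypothesis (W) excludes bounded interactions and the exponent $\gamma=2$. The singularity is used to give $w''$ finite moments, and it seems likely that convexity alone would suffice. Non-convex traps, the edge of the droplet and the decay of the one-particle density matrix are not treated here.

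\subsection{Organisation and notation}
Section~\ref{sec:tools} proves a priori bounds and the variational formula. Section~\ref{sec:micro} constructs the thermodynamic limit. Section~\ref{sec:hom} solves the homogenisation problem and completes Theorem~\ref{thm:thermo}. Section~\ref{sec:clt} proves Theorems~\ref{thm:clt} and~\ref{thm:phonon}, and Section~\ref{sec:trap} treats the trap. Standard facts on ground states are collected in the Appendix.

We call the two models the \emph{ring} and the \emph{trap}. Constants $c,C$ are independent of $N$ and of particle labels, and are locally uniform in $\ell$. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$ and $I_N=\Z\cap(-N/2,N/2]$. Inner products are antilinear in the first variable.

\section{Convexity techniques for ground states}\label{sec:tools}

In this section we treat both models at once. On the ring, we factor out the centre of mass and write the positions as $X_j=j\ell+\zeta_j$. Here $\zeta$ lies in the Euclidean space $\VV$ of real $N$-periodic sequences with zero sum. In the trap, $\VV=\R^N$ and the positions are $X_1,\dots,X_N$. Put
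\[
d_{j,m}=X_{j+m}-X_j,\qquad r_j=d_{j,1},\qquad D=\{\text{all }r_j>0\}\subset\VV .
\]
Then $\Psi=e^{-S}$ is the ground state of the Dirichlet operator $H=-\frac12\Delta+U$ on the convex set $D$, where $U$ is the potential energy. Let $E$ be its energy, and set $A=\nabla^2S$ and $Q=\nabla^2U$. One has
\begin{equation}\label{eq:Q}
\langle v,Qv\rangle=\sum_{j,m}w''(d_{j,m})|v_{j+m}-v_j|^2+N^{-2}\sum_jV''(X_j/N)|v_j|^2 ,
\end{equation}
where the last sum is absent on the ring. There, $j$ runs over one period, and $A,Q$ are extended by zero on constant sequences. On $\VV$ we have $Q\ge\kappa^2$ for some $\kappa>0$ depending on $N$, with $\kappa=c/N$ in the trap. By Proposition~\ref{prop:BL}, $A\ge\kappa$ on $\VV$. In particular $\Psi^2$ is log-concave.

\subsection{Moments of the gaps}

\begin{lem}\label{lem:mom}
For every $q\ge1$, $\E r_j^{-q}\le C_q$. Consequently
\begin{equation}\label{eq:mom}
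\|w^{(n)}(d_{j,m})\|_q\le C_q\,m^{-\gamma-n},\qquad n=0,1,2 .
\end{equation}
On the ring, also $\E r_j^q\le C_q$.
\end{lem}

\begin{proof}
Products of bump functions centred on a lattice give $E\le CN$ in the trap, and
\begin{equation}\label{eq:trial}
0\le E_N(\ell)\le CN(\ell^{-2}+\ell^{-\gamma}+\ell^{-\gamma'}),\qquad\ell>0,
\end{equation}
on the ring. We claim that, as quadratic forms,
\begin{equation}\label{eq:surgery}
w(r_j)\le C(H-E+1).
\end{equation}
Apply to a test function the translation which widens $r_j$ by $1$ and keeps the other gaps. The kinetic energy is unchanged. No distance decreases, so the interaction drops by at least $w(r_j)-w(1)$.

On the ring we obtain a state for the length $L+1$. Writing $E(L)$ for the energy at length $L$, this gives $H-w(r_j)+w(1)\ge E(L+1)$. Since $E(L)$ is convex (Proposition~\ref{prop:BL}), $E(L)-E(L+1)\le\frac2LE(L/2)\le C$. In the trap, we move the particles $i>j$, which raises the external energy by at most $C+CU/N$. Hence $(1+C/N)H-w(r_j)+C\ge E$. In both cases \eqref{eq:surgery} follows.

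For $F$ bounded and Lipschitz, $\langle F(r_j)\Psi,(H-E)F(r_j)\Psi\rangle=\E F'(r_j)^2$. With $F(r)=(r+\eta)^{-q/2}$, \eqref{eq:surgery} yields
\[
\E\big[(w(r_j)-C-Cq^2r_j^{-2})F(r_j)^2\big]\le0 .
\]
The first factor exceeds $1$ for small $r_j$, so letting $\eta\to0$ bounds $\E r_j^{-q}$. By convexity, $\E(d_{j,m}/m)^{-q}\le C_q$, which with (W) gives \eqref{eq:mom}. On the ring, $r_j$ is positive and log-concave with mean $\ell$, so all its moments are bounded.
\end{proof}

\subsection{The ground state diffusion}

The operator $\K=\Psi^{-1}(H-E)\Psi=-\frac12\Delta+\nabla S\cdot\nabla$ is self-adjoint on $L^2(\Psi^2)$, with quadratic form $\frac12\E|\nabla\Phi|^2$. Differentiating the equation $\frac12\Delta S-\frac12|\nabla S|^2+U=E$ gives
\begin{equation}\label{eq:newton}
\K\,\partial_jS=\partial_jU,\qquad \K A=Q-A^2 .
\end{equation}
By Lemma~\ref{lem:reg}, the entries of $\nabla S$ and $A$ have all moments and belong to $\Dom\K$.

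We realise all models on one Wiener space, carrying the increments of independent two-sided Brownian motions $(B_j)_{j\in\Z}$. Let $\F_t$ be generated by the increments up to time $t$. Let $T_t$ be the time shift, acting on random variables, and let $\partial$ be its generator on $L^2(\P)$. Let $\tau$ be the shift $B_j\mapsto B_{j+1}$. Let $\tau_N$ permute $(B_j)_{j\in I_N}$ cyclically in the same direction and fix the other motions. Both commute with $T_t$ and preserve $\F_0$. For every $m\in\Z$ and $q<\infty$, $\tau_N^m\to\tau^m$ strongly on $L^q$, since they eventually agree on functions of finitely many $B_j$.

The semigroup $e^{-t\K}$ is that of the diffusion
\[
\dd X=-\nabla S(X)\,\dd t+\dd B ,
\]
which never leaves $D$, by the Feynman--Kac formula. Here $B=(B_1,\dots,B_N)$ in the trap. On the ring, $B$ is the projection of $(B_j)_{j\in I_N}$ onto $\VV$. As $A\ge\kappa$, two solutions with the same noise approach each other at rate $e^{-\kappa t}$. Thus the stationary solution is unique and has the form $T_tX$, where $X$ is $\F_0$-measurable with law $\Psi^2$. On the ring, uniqueness gives $\zeta_j=\tau_N^j\zeta_0$.

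Let $\Phi\in\Dom\K$, and let $v\in\Dom\partial$ be $\F_0$-measurable. The Markov property gives $\E[\Phi(X)\,T_{-t}v]=\E[v\,e^{-t\K}\Phi(X)]$ for $t\ge0$. Differentiating at $t=0$, we obtain the identity
\begin{equation}\label{eq:star}
\E[\Phi\,\partial v]=\E[v\,\K\Phi].
\end{equation}
We denote by $\V$ the space of bounded, complex, $\F_0$-measurable elements of $\Dom\partial$.

\subsection{A variational formula}

For $f$ in the complexification of $\VV$, let $Y_f=\sum_jf_j(X_j-\E X_j)$. Let $\nu_f$ be the spectral measure of $\K$ in $Y_f$, and put $\pi_f(\dd\omega)=2\omega\,\nu_f(\dd\omega)$. This measure has mass $|f|^2$ and is supported in $[\kappa,\infty)$.

\begin{prop}\label{prop:var}
For every $s\in\R$,
\begin{equation}\label{eq:var}
\int\frac{\dd\pi_f}{\omega^2+s^2}=\max_{v\in\V^N}\ \E\Big[2\operatorname{Re}\langle f,v\rangle-|(\partial+is)v|^2-\langle v,Qv\rangle\Big].
\end{equation}
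In particular, $\int\omega^2\dd\pi_f\le\E\langle f,Qf\rangle$.
\end{prop}

\begin{proof}
Let $\Phi=(\K-is)^{-1}Y_f=\int_0^\infty e^{ist}e^{-t\K}Y_f\,\dd t$ and $u=\nabla\Phi$. The contraction property gives $|u|\le|f|/\kappa$. Differentiating the equation for $\Phi$ gives $(\K+A-is)u=f$, and $u\in\Dom\K$ by Lemma~\ref{lem:reg}. The left side of \eqref{eq:var} equals $2\langle\Phi,\K\Phi\rangle=\E|u|^2$.

Let $v\in\V^N$ and $\mathcal Lv=(\partial+is+A)v$. Applying \eqref{eq:star} to $u_j$ and $v_j$, we get $\E\langle f,v\rangle=\E\langle u,\mathcal Lv\rangle$. Applying it to $A_{ij}$ and $\bar v_iv_j$, and using \eqref{eq:newton}, we get
\[
2\operatorname{Re}\E\langle\partial v,Av\rangle=\E\langle v,(Q-A^2)v\rangle .
\]
Therefore $\E|(\partial+is)v|^2+\E\langle v,Qv\rangle=\E|\mathcal Lv|^2$, and the functional in \eqref{eq:var} equals
\[
\E|u|^2-\E|u-\mathcal Lv|^2 .
\]
It remains to solve $\mathcal Lv=u$. Let $J(t,t')$ be the propagator from time $t$ to time $t'$ of the linear equation $\dot z=-(T_tA)z$. Its norm on $\VV$ is at most $e^{-\kappa(t'-t)}$. Hence $v=\int_{-\infty}^0e^{ist}J(t,0)T_tu\,\dd t$ belongs to $\V^N$, and it is a solution.

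Finally, deterministic multiples of $f$ show that \eqref{eq:var} is at least $|f|^4/(s^2|f|^2+\E\langle f,Qf\rangle)$. This implies $\int\frac{s^2\omega^2}{s^2+\omega^2}\dd\pi_f\le\E\langle f,Qf\rangle$, and we let $s\to\infty$.
\end{proof}

On the ring, let $\mathrm e_k=N^{-1/2}(e^{ikj})_j$ for $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]\setminus\{0\}$, and let $\pi_k=\pi_{\mathrm e_k}$. By cyclic symmetry, $\pi_f=\sum_k|\hat f_k|^2\pi_k$ whenever $f=\sum_k\hat f_k\mathrm e_k$. Given positive weights $(a^N_m)_{m\ge1}$ and $\alpha,k\in\R$, put $[m]_k=\int_0^me^{ikx}\dd x$ and
\begin{equation}\label{eq:J}
\J_N(k,\alpha)=\inf_{\chi\in\V,\ \E\chi=0}\E\Big[|\alpha+(\partial+i\alpha k)\chi|^2+\sum_{m\ge1}a^N_m\big|[m]_k+e^{ikm}\tau_N^m\chi-\chi\big|^2\Big].
\end{equation}

\begin{corr}\label{cor:ring}
On the ring, with $a^N_m=w''(d_{0,m})$,
\begin{equation}\label{eq:ringvar}
\int\frac{k^2\,\dd\pi_k}{\omega^2+\alpha^2k^2}=\frac1{\J_N(k,\alpha)},\qquad\int\Big(\frac{\omega^2}{k^2}+\frac{k^2}{\omega^2}\Big)\dd\pi_k\le C .
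\end{equation}
Moreover, for every $q\ge1$,
\begin{equation}\label{eq:log}
\|\zeta_j-\zeta_0\|_q\le C_q\sqrt{\log(2+|j|)},\qquad\|\zeta_0\|_q\le C_q\sqrt{\log N}.
\end{equation}
\end{corr}

\begin{proof}
For $f=\mathrm e_k$, the functional in \eqref{eq:var} is concave and invariant under $(v_j)\mapsto(e^{ik}\tau_Nv_{j-1})$. By averaging, we may restrict it to $v_j=N^{-1/2}e^{ikj}\tau_N^j\psi$. Take $s=\alpha k$, write $\psi$ as a multiple of $1+ik\chi$, and optimise over the multiple. This gives the first formula.

The term $m=1$ and the Cauchy--Schwarz inequality give $\J_N(k,0)\ge|[1]_k|^2/\E[1/a_1^N]\ge c$. Also $\E\langle\mathrm e_k,Q\mathrm e_k\rangle\le Ck^2$ by \eqref{eq:mom}. This proves the second formula. It follows that $\E|Y_f|^2\le C\sum_k|\hat f_k|^2/|k|$, which gives \eqref{eq:log} for $q=2$. Log-concavity extends it to all $q$.
\end{proof}

We will also use the following form of Stein's method. Let $f,g\in\VV$, let $Z$ be a real affine function of $X$, and put $\Theta(t)=\E[Ze^{itY_f}]$. Since $\E[\K Y_g\,Ze^{itY_f}]=\frac12\E[g\cdot\nabla(Ze^{itY_f})]$, we have
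\begin{align}
\big|\Theta'(t)+\tfrac t2\langle f,g\rangle\Theta(t)\big|&\le\|Z\|_2\,\|Y_f-\K Y_g\|_2+\tfrac12|g\cdot\nabla Z|,\label{eq:stein}\\
\|Y_f-\K Y_g\|_2^2&=\tfrac12\int\omega^{-1}\dd\pi_f-\langle f,g\rangle+\tfrac12\int\omega\,\dd\pi_g .\label{eq:stein2}
\end{align}

\section{The ground state at microscopic scale}\label{sec:micro}

The drift $\nabla S$ is not local, but by \eqref{eq:newton} its evolution is driven by the force $\nabla U$. We use this to compare two systems which share their noise on a window.

\begin{lem}\label{lem:compare}
Let $X,X'$ be two systems, each a ring or a trap, driven by the same Brownian motions at the labels $|j-j_0|\le2R$. Elsewhere their noises may be equal or independent. Suppose that the window $\mathcal W=\{|j-j_0|\le3R\}$ lies inside the set of labels of each system. Suppose also that, on $\mathcal W$, the gaps have bounded moments of all orders and the external forces are $O(1/R)$ in $L^2$. Then
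\[
\frac1R\sum_{|j-j_0|\le R}\E|r_j-r_j'|\le C\sqrt{\frac\Delta R},\qquad\text{where }\ \Delta=\max_{i,j\in\mathcal W}\|(X_j-X_i)-(X_j'-X_i')\|_2 .
\]
\end{lem}

\begin{proof}
Let $\theta_j=\theta((j-j_0)/R)$, where $\theta\ge0$ is smooth, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let a bar denote the average with weights $\theta_j$. Put $z_j=X_j-X_j'-\overline{X-X'}$ and $p_j=\partial_jS(X)-\partial_jS'(X')$. Then $\|z_j\|_2\le\Delta$ on $\mathcal W$. Where $\theta_j\ne0$, the Brownian terms cancel in $z_j$, so that $\partial z_j=-(p_j-\bar p)$. By \eqref{eq:star} and \eqref{eq:newton},
\[
\sum_j\theta_j\E\big[z_j(\partial_jU(X)-\partial_jU'(X'))\big]=-\sum_j\theta_j\E(p_j-\bar p)^2\le0 .
\]
By \eqref{eq:mom}, the pairs with $m>R$ contribute $O(1/R)$ in $L^2$ to each force, and so does the external potential. Summing by parts in the remaining terms,
\[
\sum_{m\le R}\sum_j\E\Big[(\theta_{j+m}z_{j+m}-\theta_jz_j)\big(w'(d_{j,m})-w'(d'_{j,m})\big)\Big]\le C\Delta .
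\]
The first factor equals $\theta_j(d_{j,m}-d'_{j,m})+(\theta_{j+m}-\theta_j)z_{j+m}$. As $\sum_j|\theta_{j+m}-\theta_j|\le Cm$, the second part contributes at most $C\Delta\sum_m m^{-\gamma}$. The first part gives non-negative terms, because $w$ is convex. Keeping only $m=1$ and using (W),
\[
\sum_{|j-j_0|\le R}\E\frac{(r_j-r_j')^2}{(1+r_j+r_j')^{\gamma'+2}}\le C\Delta .
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{prop}\label{prop:limit}
There are $\F_0$-measurable variables $r^\ell>0$ with the following property. If $N\to\infty$ and $\ell_N\to\ell$, then for every fixed $j$ and $q<\infty$ the gap $r_j$ of the ring $(N,\ell_N)$ converges to $\tau^jr^\ell$ in $L^q$. The map $\ell\mapsto r^\ell$ is continuous in $L^q$.
\end{prop}

\begin{proof}
Let $\Phi(B)$ and $\Phi'(B)$ be the gaps $r_0$ of the rings $(N,\ell)$ and $(N',\ell')$, as functions of the noise. Put $R=\lfloor\min(N,N')/7\rfloor$. Drive the two rings by noises which agree for $|j|\le2R$ and are independent elsewhere. By \eqref{eq:log}, $\Delta\le C\sqrt{\log R}+6R|\ell-\ell'|$. Lemma~\ref{lem:compare} thus provides a label $|j|\le R$ with
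\[
\E|r_j-r_j'|\le\epsilon:=C\big(R^{-1}\sqrt{\log R}+|\ell-\ell'|\big)^{1/2}.
\]
After relabelling both rings cyclically, this reads $\E|\Phi(B)-\Phi'(\tilde B)|\le\epsilon$. Here $\tilde B$ agrees with $B$ on an interval $I\subset[-3R,3R]$ of labels and is independent of it elsewhere.

Let $\E_I$ be the conditional expectation given $(B_i)_{i\in I}$. Conditioning in turn on $B$, on $\tilde B$ and on their common part shows that each of $\Phi-\E_I\Phi'$, $\E_I\Phi-\Phi'$ and $\E_I\Phi-\E_I\Phi'$ has $L^1$ norm at most $\epsilon$. Hence $\|\Phi(B)-\Phi'(B)\|_1\le3\epsilon$. This gives convergence and continuity in $L^1$ for $j=0$. Lemma~\ref{lem:mom} and $r_j=\tau_N^jr_0$ give the rest.
\end{proof}

The process $\X_{N,\ell}$ is recovered from the gaps by Palm inversion. Let $\tilde\P=(r_0/\ell)\P$ and, given the gaps, let $y$ be uniform in $(0,r_0)$. By cyclic symmetry, $\X_{N,\ell}$ has the law under $\tilde\P$ of
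\begin{equation}\label{eq:palm}
\sum_{j\in\Z}\delta_{j\ell+\eta_j},\qquad\eta_j=\zeta_j-\zeta_0-y .
\end{equation}
By Proposition~\ref{prop:limit}, $\X_{N,\ell}$ converges to the stationary process $\X_{\infty,\ell}$ whose gaps under the Palm measure are $(\tau^jr^\ell)_j$. By Lemma~\ref{lem:mom}, the number of points in a fixed compact set has all moments bounded uniformly in $N$.

\section{Homogenisation and the sound velocity}\label{sec:hom}

We now show that a single coefficient governs both the sound mode and the compressibility. Put
\[
d^\ell_m=\sum_{i=0}^{m-1}\tau^ir^\ell,\qquad a_m=w''(d^\ell_m).
\]
Call a pair of $\F_0$-measurable variables $(b,e)\in L^2\times L^1$ a \emph{gradient} if
\begin{equation}\label{eq:curl}
T_te-e=\int_0^tT_{t'}(\tau b-b)\,\dd t'\qquad\text{for all }t .
\end{equation}
We write $e^{(m)}=\sum_{i=0}^{m-1}\tau^ie$ and define
\[
\En_\ell(b,e)=\E|b|^2+\sum_{m\ge1}\E\big[a_m|e^{(m)}|^2\big],\qquad\ah(\ell)=\inf_{\chi\in\V\text{ real}}\En_\ell(\partial\chi,1+\tau\chi-\chi).
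\]
One has $0<1/\E[1/a_1]\le\ah(\ell)<\infty$.

\subsection{The cell problem}

\begin{lem}\label{lem:cell}
Every gradient satisfies $\En_\ell(b,e)\ge|\E b|^2+\ah(\ell)|\E e|^2$.
\end{lem}

\begin{proof}
We may assume that $(b,e)$ is real with finite energy. Subtracting a constant from $b$, we may also assume $\E b=0$. Let $\lambda=\E e$. For $j,t\ge0$ put
\[
u(j,t)=e^{(j)}-j\lambda+\int_0^tT_{t'}\tau^jb\,\dd t' .
\]
This variable is $\F_t$-measurable, and by \eqref{eq:curl},
\[
\partial_tu(j,t)=T_t\tau^jb,\qquad u(j+m,t)-u(j,t)=T_t\tau^j(e^{(m)}-m\lambda).
\]
Both $\tau$ and $(T_t)$ are ergodic. Hence $\|u(j,t)\|_1=o(R)$ as $R\to\infty$, uniformly for $j,t\le2R$.

Fix $\vartheta\in C_c^\infty((0,1)^2)$ with integral $1$, and let $[\,\cdot\,]^R$ denote truncation to $[-R,R]$. Define
\[
u_R(j,t)=\vartheta(j/R,t/R)\,[u(j,t)]^R,\qquad\chi_R=R^{-2}\sum_j\int T_{-t}\tau^{-j}u_R(j,t)\,\dd t .
\]
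Then $\chi_R\in\V$. The variables $\partial\chi_R$ and $\tau^m\chi_R-\chi_R$ are given by the same average, with $u_R$ replaced by $\partial_tu_R$ and by $u_R(j+m,t)-u_R(j,t)$ respectively.

Expand these by the product rule. The terms in which $\vartheta$ is differentiated are bounded by $C$ and $Cm$ respectively, and tend to $0$ in $L^1$ because $\|u\|_1=o(R)$. The other terms are bounded by $C|b|$ and $C|e^{(m)}-m\lambda|$. They converge in probability to $b$ and $e^{(m)}-m\lambda$, since the truncation acts with probability $o(1)$. As $\sum_m m^2\E a_m<\infty$, dominated convergence gives
\[
\En_\ell(b,e)=\lim_{R\to\infty}\En_\ell(\partial\chi_R,\lambda+\tau\chi_R-\chi_R)\ge\lambda^2\ah(\ell).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:hom}
Let $N\to\infty$ and $k\to0$, with $k=0$ allowed. Suppose that the weights in \eqref{eq:J} satisfy $a^N_m\to a_m$ in every $L^q$, $\E a^N_m\le Cm^{-\gamma-2}$ and $\E(a_1^N)^{-3}\le C$. Then $\J_N(k,\alpha)\to\alpha^2+\ah(\ell)$ for every $\alpha\in\R$.
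\end{prop}

\begin{proof}
For the upper bound, insert a fixed real, centred $\chi\in\V$ into \eqref{eq:J}. Since $\tau_N^m\chi\to\tau^m\chi$ boundedly in probability, the functional converges to $\alpha^2+\En_\ell(\partial\chi,1+\tau\chi-\chi)$.

For the lower bound, take almost minimisers $\chi_N$ and put
\[
b_N=\alpha+(\partial+i\alpha k)\chi_N,\qquad e_N=[1]_k+e^{ik}\tau_N\chi_N-\chi_N .
\]
Then $b_N$ is bounded in $L^2$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\E|e_N|^{3/2}\le\big(\E a_1^N|e_N|^2\big)^{3/4}\big(\E(a_1^N)^{-3}\big)^{1/4}\le C .
\end{equation}
Pass to weak limits $b,e$ along a subsequence. They have means $\alpha$ and $1$. The identity $(\partial+i\alpha k)e_N=(e^{ik}\tau_N-1)b_N$, integrated in time, gives \eqref{eq:curl} in the limit. Moreover,
\[
[m]_k+e^{ikm}\tau_N^m\chi_N-\chi_N=\sum_{l=0}^{m-1}e^{ikl}\tau_N^le_N\rightharpoonup e^{(m)}\quad\text{in }L^{3/2}.
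\]
After multiplication by $\sqrt{a_m^N}$, the left side converges to $\sqrt{a_m}\,e^{(m)}$ weakly in $L^1$. It is bounded in $L^2$, so the convergence is weak in $L^2$. Lower semicontinuity and Fatou's lemma give $\liminf\J_N\ge\En_\ell(b,e)$, and Lemma~\ref{lem:cell} applies.
\end{proof}

\subsection{Identification with the compressibility}

\begin{prop}\label{prop:C2}
The limit $\sigma$ exists and is $C^2$. Moreover $\sigma'(\ell)=\sum_m m\,\E w'(d_m^\ell)$ and $\sigma''(\ell)=\ah(\ell)$.
\end{prop}

\begin{proof}
Let $\sigma_N=E_N/N$. Dilating the ground state by $\lambda$ gives
\[
E_N(\lambda\ell)\le\tfrac12\lambda^{-2}\E|\nabla S|^2+\sum_{j,m}\E w(\lambda d_{j,m}),
\]
with equality at $\lambda=1$. Since $E_N$ is convex, it is therefore differentiable, with the same derivative as the right side. By \eqref{eq:newton}, $\E[\zeta\cdot\nabla U]=\E[\K\zeta\cdot\nabla S]=\E|\nabla S|^2$. Inserting $d_{j,m}=m\ell+\zeta_{j+m}-\zeta_j$, we find
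\begin{equation}\label{eq:pressure}
\sigma_N'(\ell)=\sum_{m\ge1}m\,\E w'(d_{0,m}).
\end{equation}
This is locally bounded and converges, by Proposition~\ref{prop:limit} and \eqref{eq:mom}. By \eqref{eq:trial}, $\sup_N\sigma_N(\ell)\to0$ as $\ell\to\infty$. Hence $\sigma_N$ converges, and $\sigma'$ is as stated.

Now drive the rings $(N,\ell_1)$ and $(N,\ell_2)$, with $\ell_1\neq\ell_2$, by the same noise. Mark the second by primes, and put
\[
\chi=\frac{\zeta_0-\zeta_0'}{\ell_1-\ell_2},\qquad a^N_m=\int_0^1w''\big(td_{0,m}+(1-t)d'_{0,m}\big)\,\dd t .
\]
Then $\chi\in\V$ is centred, $\partial\chi=-(\partial_0S-\partial_0S')/(\ell_1-\ell_2)$, and
\[
w'(d_{0,m})-w'(d'_{0,m})=(\ell_1-\ell_2)\,a^N_m\,(m+\tau_N^m\chi-\chi).
\]
For $\eta\in\V$ one has $\E[\eta\,\partial_0U]=\sum_m\E[(\tau_N^m\eta-\eta)w'(d_{0,m})]$. Applying \eqref{eq:star} and \eqref{eq:newton} to both rings and subtracting gives
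\[
\E\Big[\partial\eta\,\partial\chi+\sum_ma^N_m(\tau_N^m\eta-\eta)(m+\tau_N^m\chi-\chi)\Big]=0 .
\]
Thus $\chi$ is a minimiser in $\J_N(0,0)$ for these weights. Taking $\eta=\chi$ and using \eqref{eq:pressure},
\[
\J_N(0,0)=\sum_mm\,\E\big[a^N_m(m+\tau_N^m\chi-\chi)\big]=\frac{\sigma_N'(\ell_1)-\sigma_N'(\ell_2)}{\ell_1-\ell_2}.
\]
If $N\to\infty$ and $\ell_1,\ell_2\to\ell$ in any manner, then Lemma~\ref{lem:mom} and Proposition~\ref{prop:limit} verify the hypotheses of Proposition~\ref{prop:hom}. The quotient therefore tends to $\ah(\ell)$. Letting $N$ grow fast enough, we get $(\sigma'(\ell_1)-\sigma'(\ell_2))/(\ell_1-\ell_2)\to\ah(\ell)$ as $\ell_1,\ell_2\to\ell$. Since this holds at every $\ell$, the function $\sigma'$ is $C^1$ with derivative $\ah$.
\end{proof}

This completes the proof of Theorem~\ref{thm:thermo}. It also identifies the sound mode.

\begin{corr}\label{cor:mode}
If $N\to\infty$ and $k\to0$, the law of $\omega/|k|$ under $\pi_k$ converges to $\delta_\cc$. Moreover,
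\[
\epsilon_N(k):=\int\Big(\frac{\cc|k|}\omega-2+\frac\omega{\cc|k|}\Big)\dd\pi_k
\]
is bounded uniformly in $N$ and $k$, and tends to $0$ in this limit.
\end{corr}

\begin{proof}
By \eqref{eq:ringvar} and Propositions~\ref{prop:hom} and~\ref{prop:C2}, the Stieltjes transform of the law of $\omega^2/k^2$ converges to $1/(\cc^2+\alpha^2)$. The second part of \eqref{eq:ringvar} gives uniform integrability.
\end{proof}

\section{Macroscopic and mesoscopic fluctuations}\label{sec:clt}

We first prove a CLT for the displacements $\zeta_j$ on the ring, and then pass to the point process through \eqref{eq:palm}.

\begin{prop}\label{prop:gauss}
Let $f=f^N\in\VV$ satisfy
\[
\sum_k\frac{|\hat f_k|^2}{2\cc|k|}\to\varsigma^2<\infty,\qquad\sum_{|k|>\delta}|\hat f_k|^2\to0\quad\text{for every }\delta>0 .
\]
Then $Y_f\Rightarrow\Nor(0,\varsigma^2)$ under $\tilde\P$, with all moments.
\end{prop}

\begin{proof}
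Define $g$ by $\hat g_k=\hat f_k/(\cc|k|)$. Then $\frac12\langle f,g\rangle\to\varsigma^2$. By \eqref{eq:stein2} and Corollary~\ref{cor:mode},
\[
\|Y_f-\K Y_g\|_2^2=\sum_k\frac{|\hat f_k|^2}{2\cc|k|}\,\epsilon_N(k)\to0 .
\]
For $Z=r_0/\ell$ we have $|g\cdot\nabla Z|=|g_1-g_0|/\ell\le C|f|\to0$. So \eqref{eq:stein} gives $\Theta'(t)=-\varsigma^2t\,\Theta(t)+o(1)$ locally uniformly, and $\Theta(0)=1$. This proves convergence in distribution. Under $\P$, $Y_f$ is log-concave with bounded variance. All its moments are thus bounded, and they remain so under $\tilde\P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
By \eqref{eq:log} and H\"older's inequality, the variables $\eta_j$ in \eqref{eq:palm} satisfy
\begin{equation}\label{eq:eta}
\|\eta_j\|_{L^q(\tilde\P)}\le C_q\sqrt{\log(2+|j|)} .
\end{equation}

\emph{Statements 1 and 2.} In case 1, let $F(x)=h(2\pi x/L)$ and $\Lambda=L$. In case 2, let $F$ be the $L$-periodisation of $h(\cdot/\Lambda)$. The statistic is
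\[
\sum_{j\in I_N}F(j\ell+\eta_j)=\sum_{j\in I_N}\big(F(j\ell)+F'(j\ell)\eta_j+\mathcal R_j\big).
\]
Since $|\mathcal R_j|\le C\Lambda^{-2}\eta_j^2$, the remainders with $|j|\le C_0\Lambda$ sum to $O(\Lambda^{-1}\log\Lambda)$ in every $L^q$. If $C_0$ is large, the others occur only in case 2 and vanish unless $|\eta_j|\ge|j|\ell/2$. By \eqref{eq:eta}, they contribute $O(\Lambda^{-\infty})$.

Poisson summation gives $\sum_jF(j\ell)=\ell^{-1}\int_0^LF+O(\Lambda^{-\infty})$ and $\sum_jF'(j\ell)=O(\Lambda^{-\infty})$. So the centred statistic equals, up to $o(1)$ in every $L^q$,
\[
Y_f=\sum_{j\in I_N}F'(j\ell)(\zeta_j-\zeta_0).
\]
Let $\hat F_n$ be the Fourier coefficients of $F$ on $\R/L\Z$, and let $k=2\pi n/N$. By Poisson summation again,
\[
\sqrt N\hat f_k=\sum_{j\in I_N}F'(j\ell)(e^{-ikj}-1)=\frac{2\pi in}\ell\hat F_n+O(|k|\Lambda^{-\infty}).
\]
The mass at $|k|>\delta$ therefore vanishes, and
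\[
\sum_k\frac{|\hat f_k|^2}{2\cc|k|}=\frac\pi{\cc\ell^2}\sum_n|n||\hat F_n|^2+o(1),\qquad\frac\pi{\cc\ell^2}=\frac2\beta .
\]
In case 2 the sum on the right is a Riemann sum for $\frac1{2\pi}\int|q||\hat h(q)|^2\dd q$. Proposition~\ref{prop:gauss} concludes.

\emph{Statement 3.} For $j\ge1$,
\begin{equation}\label{eq:count}
\X([0,\Lambda])\ge j\iff j\ell+\eta_j\le\Lambda .
\end{equation}
Fix $t\in\R$ and take $j=\lceil\Lambda/\ell+t\sqrt{\log\Lambda}\rceil$. Since $\Lambda\le L/2$,
\[
\frac1N\sum_k\frac{|e^{ikj}-1|^2}{2\cc|k|}=\frac{\log\Lambda}{\pi\cc}+O(1).
\]
Proposition~\ref{prop:gauss}, applied to $(\zeta_j-\zeta_0)/\sqrt{\log\Lambda}$, shows that $\eta_j/\sqrt{\log\Lambda}\Rightarrow\Nor(0,1/\pi\cc)$. As $1/(\pi\cc\ell^2)=2/(\pi^2\beta)$, the CLT follows from \eqref{eq:count}. Together, \eqref{eq:eta} and \eqref{eq:count} give uniform tail bounds of every polynomial order, hence convergence of moments.

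For $\X_{\infty,\ell}$, let $N$ grow fast enough in terms of $\Lambda$ and use the last paragraph of Section~\ref{sec:micro}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phonon}]
Write $x_j=\bar x+j\ell+\zeta_j$, $q=2\pi n/L$ and $k=q\ell$. By Taylor's formula and \eqref{eq:log},
\[
\rho_n=iq\sqrt N\,e^{iq\bar x}\,Y_{\mathrm e_k}+O_{L^2}(N^{-1}\log N).
\]
The factor $e^{iq\bar x}$ shifts the energy by $q^2/2N=o(1/L)$. Up to negligible errors, the measure under study is thus the image of $q^2N\,\pi_k(\dd\omega)/2\omega$ under $\omega\mapsto L\omega$. By Corollary~\ref{cor:mode} and \eqref{eq:ringvar}, it concentrates at $L\cc|k|=2\pi|n|v_{\rm s}$, with mass $q^2N/(2\cc|k|)=2|n|/\beta$.
\end{proof}

\section{Fermions in a confining potential}\label{sec:trap}

We now consider \eqref{eq:trap}. We first couple the trap locally to the homogeneous gas, and then repeat the homogenisation with slowly varying coefficients. Since $\kappa=c/N$, Proposition~\ref{prop:BL} gives
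\begin{equation}\label{eq:poincare}
\var\Phi\le CN\,\E|\nabla\Phi|^2 .
\end{equation}
For $y\in(0,1)$ we write $j=j(y)=\lceil Ny\rceil$.

\subsection{Local equilibrium}

\begin{lem}\label{lem:bulk}
For $\epsilon N\le j\le(1-\epsilon)N$ and $q\ge1$, one has $\E r_j^q\le C_{\epsilon,q}$.
\end{lem}

\begin{proof}
By \eqref{eq:newton}, $\E\,\partial_iU=0$. Summing over $i\le j$ gives the force balance
\begin{equation}\label{eq:balance}
P_j:=-\sum_{i\le j<i'}\E w'(X_{i'}-X_i)=-\frac1N\sum_{i\le j}\E V'(X_i/N),\qquad P_0=P_N=0 .
\end{equation}
As $V''\ge c$ and $\E r_j\ge c$, we get $P_{j+1}-2P_j+P_{j-1}\le-c/N^2$. Hence $P_j\ge c_\epsilon$. On the other hand, every distance in $P_j$ is at least $r_j$. By \eqref{eq:mom}, for every $t>0$,
\[
P_j\le\sum_{m\ge1}m\min\Big(Cm^{-\gamma-1},\ |w'(t)|+C\,\P(r_j\le t)^{1/2}\Big).
\]
So there are $t,c'>0$, depending only on $\epsilon$, with $\P(r_j\le t)\ge c'$. A log-concave density is bounded by the inverse of its standard deviation. The standard deviation of $r_j$ is therefore at most $t/c'$. Chebyshev's inequality bounds its mean, and log-concavity bounds all its moments.
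\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The functions $\xi_N(y)=\E X_j/N$ are increasing, and they are bounded in $L^2(0,1)$ because $E\le CN$. Their discrete slopes $\E r_j$ lie in $[c,C_\epsilon]$ on $[\epsilon,1-\epsilon]$. Along a subsequence they converge locally uniformly to a locally Lipschitz $\xi\in L^2$, with $\ell(y):=\xi'(y)\ge c$ almost everywhere. By \eqref{eq:poincare}, $\var X_j\le CN$, so $X_j/N\to\xi(y)$ in $L^2(\P)$.

Let $y_0$ be a Lebesgue point of $\ell$. Apply Lemma~\ref{lem:compare} around the label $\lceil Ny_0\rceil$, with $R=\lfloor\delta N\rfloor$. As second system take a ring of spacing $\ell(y_0)$, whose size we send to infinity first. By \eqref{eq:log} and the differentiability of $\xi$ at $y_0$, $\limsup_N\Delta/R\to0$ as $\delta\to0$. Using Proposition~\ref{prop:limit}, we obtain
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1\delta\int_{|y-y_0|<\delta}\E\big|\tau^{-j}r_j-r^{\ell(y)}\big|\,\dd y=0 .
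\]
The integrand is locally bounded. By Vitali's covering theorem and the moment bounds,
\begin{equation}\label{eq:loceq}
\tau^{-j}d_{j,m}\to d_m^{\ell(y)}\quad\text{in }L^q\big((\epsilon,1-\epsilon)\times\Omega\big),\qquad\text{for all }m,q,\epsilon,
\end{equation}
where $\Omega$ is the Wiener space. By Proposition~\ref{prop:C2}, the limit of \eqref{eq:balance} is then \eqref{eq:profile}, for almost every $y$. Since $\sigma''>0$, it follows that $\xi$ is $C^1$.

For uniqueness, let $\xi_1,\xi_2$ be two solutions and $P=\sigma'(\xi_1')-\sigma'(\xi_2')$. Then $P$ vanishes at $0$ and $1$. It has the sign of $\xi_1'-\xi_2'$, while $P'$ has the sign of $\xi_1-\xi_2$. On a maximal interval where $P>0$, the difference $\xi_1-\xi_2$ increases. So $P'$ cannot pass from positive to negative values there, although $P$ vanishes at both ends. Hence $P\le0$. By symmetry $P=0$, and $\xi_1=\xi_2$.

Thus the whole sequence converges, and \eqref{eq:loceq} gives the last assertion of the theorem.
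\end{proof}

\subsection{Fluctuations}

For $f$ real, bounded and continuous on $(0,1)$, let $f^N=(f(y_j)/N)_j$. Let $\tilde\pi^N_f$ be the image of $N\pi_{f^N}$ under $\omega\mapsto N\omega$. It is supported in $[c,\infty)$, and its mass tends to $\|f\|_{L^2}^2$.

Call $u$ \emph{elementary} if it is real and $u'\in C_c^\infty((0,1))$. Elementary functions are dense in the real form domain of $\A$. To see this, truncate $u$, freeze it near the two endpoints, and mollify.

\begin{prop}\label{prop:trap}
The measure $\tilde\pi^N_f$ converges weakly to the spectral measure of $\A^{1/2}$ in the vector $f$.
\end{prop}

\begin{proof}
Take $s=\alpha/N$ and $v=Nu$ in \eqref{eq:var}. This gives
\[
\int\frac{\dd\tilde\pi^N_f}{\omega^2+\alpha^2}=\max_{u\in\V^N}\Big\{\frac2N\sum_jf(y_j)\operatorname{Re}\E u_j-\mathcal Q_N(u)\Big\},
\]
where
\[
\mathcal Q_N(u)=\frac1N\sum_j\E\Big[|(N\partial+i\alpha)u_j|^2+\sum_mw''(d_{j,m})|N(u_{j+m}-u_j)|^2+V''(X_j/N)|u_j|^2\Big].
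\]
It suffices to show that this maximum tends to $\langle f,(\A+\alpha^2)^{-1}f\rangle$ for each $\alpha>0$. Let $\mathcal Q$ be the quadratic form of $\A+\alpha^2$.

\emph{Upper bound.} For maximisers, $\mathcal Q_N(u)$ is bounded, because $V''\ge c$. Define on $(0,1)\times\Omega$
\[
\bar u_N(y)=\tau^{-j}u_j,\qquad b_N(y)=\tau^{-j}(N\partial+i\alpha)u_j,\qquad e_N(y)=\tau^{-j}N(u_{j+1}-u_j).
\]
The first two are bounded in $L^2$. By Lemma~\ref{lem:bulk} and the argument of \eqref{eq:holder}, the third is bounded in $L^{3/2}$ locally in $y$. Let $\bar u,b,e$ be weak limits along a subsequence, and put $\phi(y)=\E\bar u(y)$. Then $\E b=i\alpha\phi$ and $\E e=\phi'$. Moreover,
\[
(\partial+i\alpha/N)e_N(y)=\tau b_N(y+\tfrac1N)-b_N(y),\qquad\tau^{-j}N(u_{j+m}-u_j)=\sum_{l=0}^{m-1}\tau^le_N(y+\tfrac lN).
\]
Shifts by $l/N$ do not affect weak limits. So $(b(y),e(y))$ is a gradient for almost every $y$, and the last sum converges weakly to $e^{(m)}(y)$. We argue as in Proposition~\ref{prop:hom}, using \eqref{eq:loceq} and discarding the non-negative terms near the endpoints. With Lemma~\ref{lem:cell} and Proposition~\ref{prop:C2}, we obtain
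\[
\liminf_N\mathcal Q_N(u)\ge\int_0^1\Big(\En_{\ell(y)}(b(y),e(y))+V''(\xi)\,\E|\bar u|^2\Big)\dd y\ge\mathcal Q(\phi).
\]
The linear term tends to $2\operatorname{Re}\int f\phi$. This proves the upper bound.

\emph{Lower bound.} Let $\phi$ be elementary and $\epsilon>0$. Both $\ah$ and $\ell\mapsto\En_\ell(\partial\chi,1+\tau\chi-\chi)$ are continuous, and the latter is convex in $\chi$. A smooth partition of unity therefore yields a finite sum $\chi_y=\sum_i\lambda_i(y)\chi_i$, with real $\chi_i\in\V$, such that
\[
\En_{\ell(y)}(\partial\chi_y,1+\tau\chi_y-\chi_y)\le\ah(\ell(y))+\epsilon\qquad\text{on the support of }\phi' .
\]
Take $u_j=\phi(y_j)+N^{-1}\phi'(y_j)\tau^j\chi_{y_j}$. Then $|N(u_{j+m}-u_j)|\le Cm$, and
\[
\tau^{-j}N(u_{j+m}-u_j)\to\phi'(y)(m+\tau^m\chi_y-\chi_y),\qquad\tau^{-j}(N\partial+i\alpha)u_j\to i\alpha\phi(y)+\phi'(y)\partial\chi_y .
\]
By \eqref{eq:loceq} and \eqref{eq:mom}, $\limsup_N\mathcal Q_N(u)\le\mathcal Q(\phi)+\epsilon\int|\phi'|^2$. The density of elementary functions concludes the proof.
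\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
Let $f=h'\circ\xi$ and $Y=Y_{f^N}$. By \eqref{eq:poincare} and Theorem~\ref{thm:local},
\[
\var\Big(\sum_jh(X_j/N)-Y\Big)\le\frac CN\sum_j\E\big|h'(X_j/N)-h'(\xi(y_j))\big|^2\to0 .
\]
So it suffices to treat $Y$. By Proposition~\ref{prop:trap},
\[
\var Y=\tfrac12\int\omega^{-1}\dd\tilde\pi^N_f\to\tfrac12\langle f,\A^{-1/2}f\rangle .
\]
Let $\phi$ be elementary and $g=N\phi^N$. By Proposition~\ref{prop:var} and \eqref{eq:mom}, $\int\omega^2\dd\tilde\pi^N_\phi\le N\E\langle g,Qg\rangle\le C$. Proposition~\ref{prop:trap} then gives
\[
\int\omega\,\dd\pi_g=\int\omega\,\dd\tilde\pi^N_\phi\to\langle\phi,\A^{1/2}\phi\rangle .
\]
Also $\langle f^N,g\rangle\to\langle f,\phi\rangle$. Hence, by \eqref{eq:stein2},
\[
\|Y-\K Y_g\|_2^2\to\tfrac12\big\|\A^{1/4}(\phi-\A^{-1/2}f)\big\|_{L^2}^2 .
\]
The function $\A^{-1/2}f$ lies in the form domain, so elementary functions $\phi$ approximate it in the form norm. Now \eqref{eq:stein} with $Z=1$ shows that the characteristic function of $Y$ satisfies $\Theta'(t)=-\frac t2\langle f,\A^{-1/2}f\rangle\Theta(t)+o(1)$ locally uniformly. This proves the theorem.
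\end{proof}

\appendix
\section{Appendix}

\subsection{Log-concavity}

\begin{prop}[Brascamp--Lieb]\label{prop:BL}
Let $D$ be open and convex, and let $\nabla^2U\ge\kappa^2>0$ on $D$. Then the Dirichlet ground state $e^{-S}$ of $-\frac12\Delta+U$ satisfies $\nabla^2S\ge\kappa$, and $\var\Phi\le\frac1{2\kappa}\E|\nabla\Phi|^2$ under $e^{-2S}$. Moreover, $\ell\mapsto E_N(\ell)$ is convex.
\end{prop}

\begin{proof}
The first two statements are Theorems 6.1 and 4.1 of \cite{BL}, with $U=+\infty$ outside $D$. For the last one, $U$ is jointly convex in $(\zeta,\ell)$. By Pr\'ekopa's theorem, $\langle G,(e^{t\Delta/2n}e^{-tU/n})^nG\rangle$ is log-concave in $\ell$ when $G$ is a Gaussian. By the Trotter--Kato formula, so is $\langle G,e^{-tH}G\rangle$. Now let $t\to\infty$.
\end{proof}

\subsection{Elliptic estimates}

Fix $N$ and put $M=1+|X|^2+\sum_jr_j^{-1}$. Call a function on $D$ \emph{tame} if it is bounded by a constant times a power of $M$. Tame functions have all moments, by Lemma~\ref{lem:mom} and log-concavity.

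\begin{lem}\label{lem:reg}
The derivatives of $S$ of orders $1,2,3$ are tame, and so is $\nabla^2\Phi$ for the function $\Phi$ in the proof of Proposition~\ref{prop:var}. If $F$ is smooth and $F$, $\nabla F$ and $(-\frac12\Delta+\nabla S\cdot\nabla)F$ are tame, then $F\in\Dom\K$.
\end{lem}

\begin{proof}
The functions $U,\nabla U,\nabla^2U$ are tame. Rescale the ball of radius $cM(x)^{-n}$ around $x$ to unit size, with $n$ large. The rescaled equation for $\Psi$ has a potential bounded in $C^2$. Harnack's inequality and the interior Schauder estimates \cite{GT} show that $\nabla^l\Psi/\Psi$ is tame for $l\le3$. This proves the claim on $S$. The same rescaling and the Schauder estimates apply to the equation $(\K-is)\Phi=Y_f$, whose solution is Lipschitz.

Finally, let $\theta\in C_c^\infty(\R)$ equal $1$ near $0$. Then $\theta(M/n)F\to F$ in the form norm of $\K$. Since $C_c^\infty(D)$ is a form core, integration by parts against it shows that $F\in\Dom\K$.
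\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AT} S. Andres and P. Taylor. Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model. \emph{J. Stat. Phys.} 182, 2021.
\bibitem{AW} S. Armstrong and W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem{BGPS} G. Benfatto, G. Gallavotti, A. Procacci and B. Scoppola. Beta function and Schwinger functions for a many fermions system in one dimension. \emph{Comm. Math. Phys.} 160, 1994.
\bibitem{BM} G. Benfatto and V. Mastropietro. Drude weight in non solvable quantum spin chains. \emph{J. Stat. Phys.} 143, 2011.
\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26, 1998.
\bibitem{Bou} J. Boursier. Optimal local laws and CLT for the circular Riesz gas. arXiv:2112.05881.
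\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{BrD} Y. Brun and J. Dubail. The inhomogeneous Gaussian free field, with application to ground state correlations of trapped 1d Bose gases. \emph{SciPost Phys.} 4, 2018.
\bibitem{CODC} R. Citro, E. Orignac, S. De Palo and M. L. Chiofalo. Evidence of Luttinger-liquid behavior in one-dimensional dipolar quantum gases. \emph{Phys. Rev. A} 75, 2007.
\bibitem{DPZ} M. Dalmonte, G. Pupillo and P. Zoller. One-dimensional quantum liquids with power-law interactions: the Luttinger staircase. \emph{Phys. Rev. Lett.} 105, 2010.
\bibitem{DL1} A. Deleporte and G. Lambert. Universality for free fermions and the local Weyl law for semiclassical Schr\"odinger operators. \emph{J. Eur. Math. Soc.}; arXiv:2109.02121.
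\bibitem{DL2} A. Deleporte and G. Lambert. Central limit theorem for smooth statistics of one-dimensional free fermions. arXiv:2304.12275.
\bibitem{FS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.
\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.
\bibitem{GT} D. Gilbarg and N. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{Hal} F. D. M. Haldane. Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids. \emph{Phys. Rev. Lett.} 47, 1981.
\bibitem{Joh} K. Johansson. On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations. \emph{Bull. Sci. Math.} 112, 1988.
\bibitem{Kil} R. Killip. Gaussian fluctuations for $\beta$ ensembles. \emph{Int. Math. Res. Not.}, 2008.
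\bibitem{Lam} G. Lambert. Mesoscopic central limit theorem for the circular $\beta$-ensembles and applications. \emph{Electron. J. Probab.} 26, 2021.
\bibitem{LLW} G. Lambert, M. Ledoux and C. Webb. Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47, 2019.
\bibitem{ML} D. Mattis and E. H. Lieb. Exact solution of a many-fermion system and its associated boson field. \emph{J. Math. Phys.} 6, 1965.
\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{Nel} E. Nelson. Derivation of the Schr\"odinger equation from Newtonian mechanics. \emph{Phys. Rev.} 150, 1966.
\bibitem{NSS} S. Neukamm, M. Sch\"affner and A. Schl\"omerkemper. Stochastic homogenization of nonconvex discrete energies with degenerate growth. \emph{SIAM J. Math. Anal.} 49, 2017.
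\bibitem{SLMS} N. R. Smith, P. Le Doussal, S. N. Majumdar and G. Schehr. Full counting statistics for interacting trapped fermions. \emph{SciPost Phys.} 11, 2021.
\bibitem{Sut} B. Sutherland. Exact results for a quantum many-body problem in one dimension. \emph{Phys. Rev. A} 4, 1971.
\end{thebibliography}

\end{document}
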